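# Uniqueness of physical solutions to the supercooled Stefan problem, with drift, resetting or common noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the one-dimensional supercooled Stefan problem has exactly one physical solution for every initial probability law and every feedback strength. The front is a Lipschitz function of the initial law, from the Wasserstein-1 distance to $L^1_{\rm loc}$. Uniqueness also holds with a Lipschitz drift, for the mean-field integrate-and-fire equation, and path by path under a common Brownian noise. We deduce propagation of chaos through blow-ups. For the Stefan problem the rate is $N^{-1/2}$, and with common noise it is polynomial. We use a decomposition of an absorbed process into a regular part and a monotone part, similar to Ledger's, to obtain a contraction instead of tightness.

## 1. Introduction

### 1.1 The equations

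Let $\alpha>0$, let $\xi\ge0$ have law $\mu$, and let $B$ be an independent Brownian motion. Let $b:\mathbb R\to\mathbb R$ be Lipschitz with constant $L$. The unknown front $\Lambda$ is nondecreasing and right-continuous. We set $\Lambda_{0-}=0$, $X_{0-}=\xi$ and $\Delta\Lambda_t=\Lambda_t-\Lambda_{t-}$.

**Absorption.** The first equation is
$$X_t=\xi+\int_0^t b(X_s)\,ds+B_t-\Lambda_t,\qquad \tau=\inf\{t\ge0:X_t\le0\},\qquad \Lambda_t=\alpha\,\mathbb P(\tau\le t).\tag{A}$$
For $b=0$ this is the probabilistic form of the supercooled Stefan problem [7]. The front can jump (a *blow-up*), and (A) does not determine the jump sizes. A solution is *physical* if
$$\Delta\Lambda_t=\inf\{y>0:\ \alpha\,\mathbb P(\tau\ge t,\ X_{t-}\le y)<y\}\qquad\text{for all }t\ge0.\tag{1}$$
We use only half of this condition. Call a solution *admissible* if
$$\alpha\,\mathbb P(\tau\ge t,\ X_{t-}\le y)\ge y\qquad\text{for all }t\ge0\text{ and }0\le y<\Delta\Lambda_t.\tag{2}$$

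**Resetting.** For $\alpha<1$, the integrate-and-fire equation of Delarue, Inglis, Rubenthaler and Tanré [6] is
$$X_t=\xi+\int_0^t b(X_s)\,ds+B_t-\Lambda_t+M_t,\quad M_t=\#\{s\in[0,t]:X_{s-}\le\Delta\Lambda_s\},\quad \Lambda_t=\alpha\,\mathbb E M_t<\infty.\tag{R}$$
Here $1-X$ is the membrane potential and $M$ counts spikes. We read (1) and (2) with $\tau=\infty$. Every physical solution in the sense of [6, Def. 2.2] is admissible. Condition (2) gives $\Delta\Lambda\le\alpha<1$, so $X_t>0$ for all $t\ge0$.

**Common noise.** For a continuous function $f$, consider
$$X_t=\xi+B_t+f_t-\Lambda_t,\qquad \tau=\inf\{t\ge0:X_t\le0\},\qquad\Lambda_t=\alpha\,\mathbb P(\tau\le t).\tag{C}$$
Let $W$ be another independent Brownian motion. Conditioning on $W$ turns the common-noise problem of [14, 15] into (C) with $f=\rho W$, after a linear change of time.

### 1.2 Previous results

**The Stefan problem.** Cuchiero, Rigger and Svaluto-Ferro [4] showed that the minimal solution is physical when $\mathbb E\xi<\infty$; see also [15]. They proved propagation of chaos for a perturbed particle system. For general data they left open both the uniqueness of physical solutions and the convergence of the unperturbed system. Baker [1] related uniqueness to continuity under shifts of the data. Uniqueness is known in the following cases.

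- Delarue, Nadtochiy and Shkolnikov [7] treat bounded densities that change monotonicity finitely often on compact sets.
- Mustapha and Shkolnikov [19] treat a class of oscillating densities.
- Muñoz [18] shows, for any density, that short-time uniqueness implies global uniqueness. With [13], this covers densities bounded by $\alpha^{-1}-cx^n$ near $0$.
- Blore and Hambly [3] (September 2026) treat bounded, possibly non-integrable, densities whose minimal solution is continuous on some interval $(0,\varepsilon)$. They note that the remaining case is that of jumps accumulating at time $0$.

**Integrate-and-fire.** Global well-posedness is known for small $\alpha$, where there is no blow-up [5]. Physical solutions were constructed in [6], and their uniqueness was left open there. Continuation after blow-up is studied in [8], and uniqueness after blow-up is still described as open in [10].

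**Common noise.** Ledger and Søjmark proved uniqueness when $\mu$ has a density with supremum below $1/\alpha$, which excludes blow-ups [13]. They showed that limit points of the particle system are *relaxed* solutions, which need not be adapted to $W$ [14]. They also constructed an adapted minimal solution [15].

The quantitative results on the particle system that I know of, such as [2], exclude blow-ups.

### 1.3 New results

In the following theorems, initial laws are arbitrary probability measures on $[0,\infty)$. No density or moment is required.

**Theorem 1.** *Let $\Lambda^1,\Lambda^2$ be admissible solutions of (A) with initial laws $\mu^1,\mu^2$. For every $T>0$,*
$$\int_0^T|\Lambda^1_t-\Lambda^2_t|\,dt\le C(\alpha,b,T)\int_0^\infty\frac{|\mu^1([0,x])-\mu^2([0,x])|}{1+x^2}\,dx.\tag{3}$$
*In particular, (A) has at most one physical solution.*

The integral on the right is at most the Wasserstein-1 distance between $\mu^1$ and $\mu^2$.

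**Theorem 2.** *For every $\alpha\in(0,1)$, every Lipschitz $b$ and every $\mu$, equation (R) has at most one admissible solution.*

Suppose that $\xi$ is bounded away from $0$ and has all moments. Then [6, §4] shows that a physical solution exists, and that uniqueness implies propagation of chaos for the neuronal network. Theorem 2 makes this conclusion unconditional.

**Theorem 3.** *Fix $\rho\ge0$, $\alpha$ and $\mu$. For almost every path of $W$, equation (C) with $f=\rho W$ has exactly one admissible solution $\Lambda$. This solution is physical and lies below every other solution. It is adapted to the augmented filtration of $W$.*

The case $\rho=0$ says that the supercooled Stefan problem has exactly one physical solution, namely the minimal one. For $\rho>0$, uniqueness holds among all functions $\Lambda$ once the path of $W$ is fixed. Hence relaxed physical solutions coincide with the adapted one.

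For the last result, take i.i.d. copies $(\xi^i,B^i)$ of $(\xi,B)$, independent of $W$. The usual particle system is
$$X^{i,N}_t=\xi^i+B^i_t+\rho W_t-\Lambda^N_t,\qquad \Lambda^N_t=\frac\alpha N\,\#\{i\le N:\tau^{i,N}\le t\},$$
where $\tau^{i,N}$ is the first time that $X^{i,N}\le0$. Cascades are resolved by
$$\Delta\Lambda^N_t=\frac\alpha N\min\big\{k\ge0:\ \#\{i:\tau^{i,N}\ge t,\ X^{i,N}_{t-}\le\alpha k/N\}\le k\big\}.\tag{4}$$
Let $\bar\tau^i$ be the first time that $\xi^i+B^i+\rho W-\Lambda\le0$. These limit particles are i.i.d. given $W$. Let $d^N_t$ be the fraction of indices $i\le N$ for which exactly one of $\tau^{i,N}$ and $\bar\tau^i$ is at most $t$.

**Theorem 4.** *There is $\gamma=\gamma(\rho)>0$, with $\gamma(0)=1/2$, such that for all $\mu$, $N$ and $T$,*
$$\mathbb E\int_0^T\big(|\Lambda^N_t-\Lambda_t|+d^N_t\big)\,dt\le C(\alpha,\rho,T)\,N^{-\gamma}.$$
*Moreover, after extending paths by zero to $[-1,0)$, we have $\Lambda^N\to\Lambda$ almost surely in Skorokhod's M1 topology.*

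The exponent $1/2$ cannot be improved uniformly in $\mu$. To see this, take $\mu=\frac12(\delta_0+\delta_R)$ and let $R\to\infty$, which leaves a binomial fluctuation. I do not claim that the exponent for $\rho>0$ is sharp. Common noise combined with a drift or with resetting is not treated.

### 1.4 Method and credit

Ledger [12, §4] writes an absorbed empirical measure as a stopped measure, which is regular in time, minus a monotone loss term. The monotone term then drops out of the M1 modulus, which measures paths through their completed graphs.

We apply a similar decomposition to distribution functions, which gives one monotone term at each point of space. The jump rule (2), read along the completed graph of $\Lambda$, gives a second monotonicity (Lemma 5). When two solutions are compared, both monotone terms drop out of a one-sided inequality. No regularity of the fronts is needed, so accumulating jumps cause no difficulty. The completed graph is used again in Section 5.

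Several ideas are borrowed. The convexity argument follows Kato's inequality and Kruzhkov's $L^1$ method [11]. Exponential weights for this problem appear in [3]. The Tarski construction of the minimal solution is from [15], and comparison with shifted solutions is in the spirit of [1, 4]. For common noise we combine monotonicity with reflection coupling [16], in the spirit of synchronization by noise [9].

## 2. The contraction inequality

In this section, solutions of (A) or (R) are admissible and satisfy $\Lambda_T\le a$. For (A) we take $a=\alpha$. For (R) we assume $a<1$. Time runs over $\{0-\}\cup[0,T]$.

### 2.1 The regular and monotone parts

Put $Y=X+\Lambda$ and
$$G_t(x)=\alpha\,\mathbb P(t<\tau,\ Y_t\le x),\qquad G_{0-}(x)=\alpha\,\mathbb P(\xi\le x).$$
For $t\ge0$, the function $G_t$ vanishes on $(-\infty,\Lambda_t]$. For $t>0$, the variable $\xi+\int_0^tb(X_s)\,ds+B_t$ has a density, by Girsanov's theorem and localization. Since $Y_t$ differs from it by an integer, $G_t$ has a density $u_t$, of mass at most $\alpha$.

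An *exit* is an absorption in (A) or a spike in (R). Let $\kappa$ be $\alpha$ times the expected counting measure of the points $(s,Y_{s-})$, where $s$ runs over exit times. At an exit, $0\le X_{s-}\le\Delta\Lambda_s$. So $\kappa$ is carried by the completed graph
$$\{(s,y):\Lambda_{s-}\le y\le\Lambda_s\},$$
and $\kappa([0,t]\times\mathbb R)=\Lambda_t$. Define
$$K_t(x)=\kappa([0,t]\times(x,\infty)),\qquad K_{0-}=0.$$
Then $K_t(x)=\Lambda_t$ for $x<0$, and $K_t(x)=0$ for $x\ge\Lambda_t$.

**Lemma 5.** *For every $x$, both $K_t(x)$ and $\max(x,\Lambda_t)-K_t(x)$ are nondecreasing in $t$.*

*Proof.* The first claim is clear. The second function is identically zero if $x<0$. Let $x\ge0$ and $s=\inf\{t:\Lambda_t>x\}$. Before time $s$, the function equals $x$. From time $s$ on, it equals $\kappa([0,t]\times(-\infty,x])$, which is nondecreasing.

It remains to check that the value at time $s$ is at least $x$. We have $\Lambda_{s-}\le x\le\Lambda_s$. If $x=\Lambda_s$, the value is $x$. Otherwise, by (2), it is
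$$\Lambda_{s-}+\alpha\,\mathbb P(\tau\ge s,\ X_{s-}\le x-\Lambda_{s-})\ge x.\qquad\square$$

Write $\mathcal A_t=\frac12\partial_xu_t-b(\cdot-\Lambda_t)u_t$. For $\psi\in C_c^\infty(\mathbb R)$, apply Itô's formula to $\int_{Y_{t\wedge\tau}}^\infty\psi(x)\,dx$ and take expectations. This gives the following identities of distributions in $x$:
$$G_t=G_{0-}+\int_0^t\mathcal A_s\,ds+K_t-\begin{cases}\Lambda_t&\text{for (A)},\\ K_t(\cdot-1)&\text{for (R)}.\end{cases}\tag{5}$$
Indeed, the mass removed at exits has distribution function $\Lambda_t-K_t$. In (R) this mass is reinserted one unit to the right.

For (A), put $F_t=G_t+\Lambda_t$ and $O=\mathbb R$.

For (R), fix a smooth function $\chi$ that equals $1$ on $(-\infty,a]$ and is supported in $(-\infty,1)$. Put
$$F_t=G_t+[\chi\,(G_t+\Lambda_t)](\cdot-1),\qquad O=\mathbb R\setminus[1,2].$$
Thus $F_t=G_t+\Lambda_t$ on $(-\infty,1)$, and $F_t=G_t$ on $(2,\infty)$. Since $\chi K_t=K_t$ and $\chi K_t(\cdot-1)=\chi\Lambda_t$, equation (5) gives
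$$F_t=F_{0-}+\int_0^t\big(\mathcal A_s+[\chi\mathcal A_s](\cdot-1)\big)\,ds+K_t.\tag{6}$$
The shifted term is supported in $[1,2]$. In both models we therefore have, on $O$,
$$F_t=F_{0-}+\int_0^t\mathcal A_s\,ds+K_t,\qquad \partial_xF_t=u_t\ \ (t>0),\tag{7}$$
and $F_t=\Lambda_t$ on $(-\infty,\Lambda_t]$ for $t\geq0$.

### 2.2 Comparing two solutions

Take two solutions of the same model, possibly with different initial laws. Write
$$m=\min(\Lambda^1,\Lambda^2),\qquad \bar m=\max(\Lambda^1,\Lambda^2),\qquad D=\bar m-m,$$
and define
$$w=F^2-F^1-(\Lambda^2-x)^+,\qquad \tilde w=F^1-F^2-(\Lambda^1-x)^+,\qquad v=w^++\tilde w^+.$$
For $t\ge0$ we have the exact formula
$$w_t(x)=x-\Lambda^1_t\qquad\text{for }x\le m_t,\tag{8}$$
and likewise for $\tilde w$. From the definitions,
$$v=0\ \text{ on }(-\infty,m),\qquad v=|F^1-F^2|\ \text{ on }[\bar m,\infty),\qquad v\le|F^1-F^2|\le v+D.\tag{9}$$

Put $b_*=\max_{[0,a]}|b|$ and $\lambda=2(1+b_*+2\alpha L)$. A *weight* is a nonnegative function $\varphi\in C^2(\mathbb R)$ such that:

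- $\varphi$ is supported in $O\cap[-2,\infty)$;
- $\varphi(x)=e^{-\lambda x}$ on $[-1,a]$, and $\varphi\le\varphi(a)$ on $[a,\infty)$;
- $\varphi(x)$ is a constant multiple of $x^{-2}$ for large $x$.

**Proposition 6.** *There is $C=C(a,b)$ such that, for every weight $\varphi$ and every $t\in[0,T]$,*
$$\int v_t\varphi\,dx+e^{-\lambda a}\int_0^tD_s\,ds\le\int v_{0-}\varphi\,dx+C\int_0^t\!\!\int v_s\big(\varphi+(1+|x|)|\varphi'|+|\varphi''|\big)\,dx\,ds.\tag{10}$$

*Proof.* The function $v$ is bounded. By multiplying $\varphi$ by a cutoff at scale $R$ and letting $R\to\infty$, we may assume that $\varphi$ has compact support.

*Step 1: dropping the monotone terms.* Put
$$j=b(\cdot-\Lambda^1)u^1-b(\cdot-\Lambda^2)u^2.$$
On $O$ we have $w_x=u^2-u^1+\mathbf 1_{\{x<\Lambda^2\}}$. Hence
$$\mathcal A^2-\mathcal A^1=\tfrac12w_{xx}+\tfrac12\delta_{\Lambda^2}+j.$$
Since $(\Lambda^2-x)^+=\max(x,\Lambda^2)-x$, equation (7) gives
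$$w_t=w_{0-}+\int_0^t\big(\tfrac12w_{xx}+\tfrac12\delta_{\Lambda^2}+j\big)\,ds-k_t\quad\text{on }O,\tag{11}$$
where
$$k_t=K^1_t+\big(\max(x,\Lambda^2_t)-K^2_t\big)-x^+.$$
We have $k_{0-}=0$, and by Lemma 5, $k_t(x)$ is nondecreasing in $t$ for every $x$.

*Step 2: the convexity inequality.* Fix $\eta\in(0,1)$. Choose a smooth convex function $g$ with $g=0$ on $(-\infty,-\eta]$ and $g'=1$ on $[0,\infty)$. Let $\zeta_\varepsilon$ be an even mollifier supported in $[-\varepsilon,\varepsilon]$, and put $w^\varepsilon=w*\zeta_\varepsilon$, with convolution in $x$ only.

Take $\varepsilon$ small and $x\in\operatorname{supp}\varphi$. By (11), $t\mapsto w^\varepsilon_t(x)$ is a Lipschitz function minus a nondecreasing function. Since $g$ is nondecreasing, the chain rule gives
$$g(w^\varepsilon_t)-g(w^\varepsilon_{0-})\le\int_0^tg'(w^\varepsilon)\Big(\tfrac12w^\varepsilon_{xx}+\tfrac12\zeta_\varepsilon(x-\Lambda^2)+j*\zeta_\varepsilon\Big)\,ds.$$
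Multiply by $\varphi$ and integrate in $x$. Integration by parts gives
$$\int g'(w^\varepsilon)w^\varepsilon_{xx}\varphi=\int g(w^\varepsilon)\varphi''-\int g''(w^\varepsilon)(w^\varepsilon_x)^2\varphi.$$
By (8), $w^\varepsilon=x-\Lambda^1$ for $x\le m-\varepsilon$. We keep only the part of the last integral that comes from this region. Since $\varphi$ decreases on $[-1,a]$,
$$\int g''(w^\varepsilon)(w^\varepsilon_x)^2\varphi\ \ge\ \varphi(m)\int_{-1}^{m-\varepsilon}g''(x-\Lambda^1)\,dx=\varphi(m)\,g'(m-\varepsilon-\Lambda^1).$$

Now let $\varepsilon\downarrow0$. For $s>0$ the function $w_s$ is continuous, and $j_s$ is bounded in $L^1_{\rm loc}$ uniformly in $s$. Dominated convergence gives
$$\int\big(g(w_t)-g(w_{0-})\big)\varphi\le\int_0^t\!\!\int\big(\tfrac12g(w)\varphi''+g'(w)j\varphi\big)\,dx\,ds+\frac12\int_0^tJ_s\,ds,$$
where
$$J=\varphi(\Lambda^2)\,g'\big(w(\Lambda^2)\big)-\varphi(m)\,g'(m-\Lambda^1).$$
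If $\Lambda^2\le\Lambda^1$, then $J=0$ by (8). If $\Lambda^1<\Lambda^2$, then $J\le\varphi(\Lambda^2)-\varphi(\Lambda^1)$, because $g'\le1=g'(0)$.

As $\eta\downarrow0$, we have $g(z)\to z^+$ uniformly and $g'(z)\to\mathbf 1_{\{z\ge0\}}$ pointwise. Therefore
$$\int w_t^+\varphi+\frac12\int_0^t\big(\varphi(\Lambda^1_s)-\varphi(\Lambda^2_s)\big)^+ds\le\int w_{0-}^+\varphi+\int_0^t\!\!\int\big(\tfrac12w^+\varphi''+\mathbf 1_{\{w\ge0\}}\,j\varphi\big)\,dx\,ds.\tag{12}$$

*Step 3: absorbing the drift.* Let $c(x)=b(x-m)$, the drift of the solution whose front is behind. Then
$$j=c\,(u^1-u^2)+r,\qquad \operatorname{supp}r\subset[\bar m,\infty),\qquad\|r\|_1\le\alpha LD.\tag{13}$$
The support statement holds because $r$ involves only the density of the solution whose front is ahead.

Put $I=\int_m^{\bar m}\varphi\,dx$. Since $\varphi\le\varphi(\bar m)$ on $[\bar m,\infty)$,
$$\int|r|\varphi\le\alpha LD\,\varphi(\bar m)\le\alpha LI.$$
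On $O$ we have $u^1-u^2=-w_x+\mathbf 1_{\{x<\Lambda^2\}}$. By (8), the set $\{w\ge0,\ x<\Lambda^2\}$ is contained in $[\Lambda^1,\Lambda^2)$. Hence
$$\int\mathbf 1_{\{w\ge0\}}\,j\varphi\le\int w^+(c\varphi)'+b_*I\,\mathbf 1_{\{\Lambda^1<\Lambda^2\}}+\alpha LI.$$

Insert this in (12), and add the same inequality with the two solutions exchanged. Since $|\varphi(\Lambda^1)-\varphi(\Lambda^2)|=\lambda I$, we obtain
$$\int v_t\varphi+\Big(\frac\lambda2-b_*-2\alpha L\Big)\int_0^tI_s\,ds\le\int v_{0-}\varphi+\int_0^t\!\!\int v\,\big(\tfrac12\varphi''+(c\varphi)'\big)\,dx\,ds.$$
The coefficient on the left equals $1$, and $I\ge e^{-\lambda a}D$. Finally, $|c'|\le L$ and $|c(x)|\le C(1+|x|)$. This proves (10). $\square$

**Proof of Theorem 1.** Here $O=\mathbb R$, so we may choose a weight that is positive on $[0,\infty)$. On that half-line, $\varphi$ is comparable to $(1+x^2)^{-1}$, and $(1+x)|\varphi'|+|\varphi''|\le C\varphi$. The function $v$ vanishes for $x<0$, and for $x\ge0$,
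$$v_{0-}(x)=\alpha\,|\mu^1([0,x])-\mu^2([0,x])|.$$
Gronwall's lemma applied to (10) gives (3). If $\mu^1=\mu^2$, the fronts agree almost everywhere, hence everywhere by right-continuity. $\square$

## 3. Proof of Theorem 2

We use Proposition 6 outside the region where mass is reinserted, and the smoothing of the heat kernel inside it.

*Reduction to short times.* Between spikes, $X$ solves an integral equation with Lipschitz coefficient. So $(X,M)$ on $[0,t)$ is determined by $\xi$, $B$ and the restriction of $\Lambda$ to $[0,t)$. It therefore suffices to show that two admissible solutions with the same initial law have the same front.

Suppose that $t_0=\inf\{t:\Lambda^1_t\ne\Lambda^2_t\}$ is finite. Then $X^1_{t_0-}$ and $X^2_{t_0-}$ have the same law on $[0,\infty)$. Restarting from these values, with fronts $\Lambda^i_{t_0+t}-\Lambda^i_{t_0-}$, we may assume $t_0=0$.

Since $\Lambda^i_0\le\alpha<1$, we can fix $a\in(\alpha,1)$ and $T_0\in(0,1]$ with $\Lambda^i_{T_0}\le a$. Section 2 applies on $[0,T_0]$, with $v_{0-}=0$. Constants below do not depend on $t$ or $T$ in this interval.

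*Outside the reset region.* Fix $a<a_1<a_2<1$. Choose a weight $\varphi$ that is positive on $[0,a_1]\cup[3,\infty)$ and vanishes on $[a_2,5/2]$. Choose $\theta\in C_c^\infty((a,4))$ with $\theta=1$ on $[a_1,3]$. Put
$$h=F^2-F^1,\qquad z=\theta h,\qquad\Phi_t=\int v_t\varphi,\qquad e_t=\Phi_t+\|z_t\|_1+D_t.$$
The function $e$ is bounded. On $[a_1,3]$ we have $v=|z|$. On the rest of $[0,\infty)$, the factor multiplying $v_s$ in (10) is at most $C\varphi$. So (10) and Gronwall's lemma give
$$\sup_{t\le T}\Phi_t+\int_0^TD_t\,dt\le C\int_0^T\|z_t\|_1\,dt.\tag{14}$$

*Inside the reset region.* Put $p=G^2-G^1$ and $d=\Lambda^2-\Lambda^1$. Then
$$h=p+[\chi(p+d)](\cdot-1).$$
In particular $h=p+d$ on $(-\infty,1)$, and so $p=h-[\chi h](\cdot-1)$. Together with (9), this gives
$$\int_0^4\big(|h_t|+|p_t|\big)\,dx\le Ce_t.\tag{15}$$
Also $p=0$ on $(-\infty,0)$.

On $(a,\infty)$ both functions $K^i$ vanish. Since $\mathcal A^2-\mathcal A^1=\frac12p_{xx}+j$, equation (6) gives, on that half-line,
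$$\partial_th-\tfrac12h_{xx}=j+\big[\chi j-\chi'p_x-\tfrac12\chi''(p+d)\big](\cdot-1).$$
By (13), $j=-cp_x+r$ with $\|r\|_1\le\alpha LD$. Moreover,
$$\partial_tz-\tfrac12z_{xx}=\theta\big(\partial_th-\tfrac12h_{xx}\big)-(\theta'h)_x+\tfrac12\theta''h.$$

Every occurrence of $p_x$, or of its shift, now has a coefficient $\psi$ that is supported in $[a,4]$ and is Lipschitz uniformly in time. Write $\psi p_x=(\psi p)_x-\psi'p$ and use (15). We obtain
$$\partial_tz-\tfrac12z_{xx}=\partial_xR^1+R^0,\qquad\|R^0_t\|_1+\|R^1_t\|_1\le Ce_t,$$
with zero initial value and all functions supported in $[a,4]$.

The spatial derivative of the heat kernel at time $t$ has $L^1$ norm at most $t^{-1/2}$. Duhamel's formula therefore gives
$$\|z_t\|_1\le C\int_0^t(t-s)^{-1/2}e_s\,ds,\qquad\text{so}\qquad\int_0^T\|z_t\|_1\,dt\le C\sqrt T\int_0^Te_t\,dt.$$

Combining this with (14) yields $\int_0^Te_t\,dt\le C\sqrt T\int_0^Te_t\,dt$. For small $T$ it follows that $e=0$ almost everywhere on $[0,T]$. By right-continuity $\Lambda^1=\Lambda^2$ on $[0,T)$, which contradicts $t_0=0$. $\square$

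## 4. Common noise

### 4.1 Comparison

Let $Q$ be any probability measure on $C([0,\infty))$, with coordinate process $Z$. Later $Q$ will be either the law of $\xi+B$ or an empirical measure.

A *barrier* is a nondecreasing right-continuous function $\ell:[0,\infty)\to\mathbb R$. Given a barrier and a continuous function $f$, put
$$\tau=\inf\{t\ge0:Z_t+f_t\le\ell_t\},\qquad(\Gamma\ell)_t=\alpha\,Q(\tau\le t),\qquad H_t(x)=\alpha\,Q(\tau<t\ \text{ or }\ Z_t+f_t\le x).$$
The infimum defining $\tau$ is attained when it is finite. We call $\ell$

- a *supersolution* for $f$ if $\Gamma\ell\le\ell$;
- a *solution* for $f$ if $\Gamma\ell=\ell$;
- a *subsolution* for $f$ if $H_t(x)\ge x$ for all $t\ge0$ and $x<\ell_t$.

For a solution $\Lambda$ we have
$$H_t(x)=\Lambda_{t-}+\alpha\,Q(\tau\ge t,\ X_{t-}\le x-\Lambda_{t-}).$$
So a solution is admissible exactly when it is a subsolution. It is physical exactly when $\Lambda_t=\inf\{x:H_t(x)<x\}$ for all $t$.

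**Lemma 7.** *The pointwise infimum $\ell[f]$ of all supersolutions for $f$ is an admissible solution. If $f\ge f'$ on $[0,t']$, then $\ell[f]\le\ell[f']$ on $[0,t')$.*

*Proof.* Supersolutions are nonnegative, and the constant $\alpha$ is one. Their infimum $\ell$ is nondecreasing and upper semicontinuous, so it is a barrier. Since $\Gamma$ preserves order, $\Gamma\ell\le\ell$. Then $\Gamma\ell$ is also a supersolution, and so $\Gamma\ell=\ell$.

Suppose that $H_t(x)<x<\ell_t$. Then $x>\ell_{t-}$. Let $\hat\ell$ equal $\ell$ before time $t$, and $x$ from time $t$ on. We have $(\Gamma\hat\ell)_t=H_t(x)<x$. By right-continuity, $\Gamma\hat\ell\le\hat\ell$ on $[0,t+\delta)$ for some $\delta>0$. Raising $\hat\ell$ to $\alpha$ from time $t+\delta$ on gives a supersolution that is below $\ell$ at time $t$. This is a contradiction, so $\ell$ is a subsolution.

For the last claim, note that $\ell[f']$ on $[0,t')$, followed by the constant $\alpha$, is a supersolution for $f$. $\square$

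**Lemma 8.** *Let $\ell$ be a subsolution for $f$, and let $\ell'$ be a supersolution for $f'$. Denote their hitting times by $\tau$ and $\tau'$. Suppose that $t_0\ge0$ and $m\ge0$ satisfy*
$$\alpha\,Q(\tau<t_0<\tau')\le m<\inf_{t\ge t_0}(f_t-f'_t).$$
*Then $\ell_t\le\ell'_t+m$ for all $t\ge t_0$. In particular, $\inf(f-f')>0$ implies $\ell\le\ell'$.*

*Proof.* Choose $\varepsilon>0$ with $f-f'\ge m+\varepsilon$ on $[t_0,\infty)$. Let
$$t_1=\inf\{t\ge t_0:\ell_t>\ell'_t+m+\varepsilon\}.$$
Take a finite $t\in[t_0,t_1]$. Then $\ell-f\le\ell'-f'$ on $[t_0,t)$. Hence, for $x\le\ell'_t+m+\varepsilon$,
$$\{\tau<t\ \text{ or }\ Z_t+f_t\le x\}\subset\{\tau'\le t\}\cup\{\tau<t_0<\tau'\},$$
and so $H_t(x)\le\ell'_t+m$.

If $\ell_t>\ell'_t+m$, then any $x$ slightly larger than $\ell'_t+m$ violates the subsolution property. Thus $\ell_t\le\ell'_t+m$ for all finite $t\in[t_0,t_1]$. Right-continuity forces $t_1=\infty$. The last statement is the case $t_0=m=0$. $\square$

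Define the barrier $S(f)=\inf_{\varepsilon>0}\ell[f-\varepsilon]$, which is nonincreasing in $f$. By Lemmas 7 and 8, every admissible solution $\Lambda$ for $f$ satisfies
$$S(f+\varepsilon)\le\ell[f]\le\Lambda\le S(f)\le\ell[f-\varepsilon]\qquad\text{for all }\varepsilon>0.\tag{16}$$

If $t'>t$ and $|f-f'|\le\varepsilon$ on $[0,t']$, then Lemma 7 gives $S_t(f')\le\ell_t[f-2\varepsilon]$. So $f\mapsto S_t(f)$ is upper semicontinuous, hence Borel. For every $t'>t$, it depends only on the restriction of $f$ to $[0,t']$.

### 4.2 An overtaking lemma

From now on, $Q$ is the law of $\xi+B$. The next lemma says that a push of size about $\sqrt t$ makes any solution overtake any admissible one. The constant does not depend on $\mu$ or $\alpha$.

**Lemma 9.** *Let $\ell$ be a subsolution for $f$, and let $\ell'$ be a supersolution for $f'$. Let $t>0$. Suppose that $f-f'$ is constant on $[t,\infty)$ and that*
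$$\min_{[0,t]}f-f'_t>3\sqrt t.$$
*Then $\ell_s\le\ell'_s+3\sqrt t$ for all $s\ge t$.*

*Proof.* Put $A(x)=\alpha\,Q(Z_t\le x)$ and $R(x)=\alpha\,Q(\min_{[0,t]}Z\le x)$. We first show that
$$R(x)-A(x)\le3\big(A(x)-A(x-\sqrt t)\big)\qquad\text{for all }x.\tag{17}$$
Let $\Psi$ be the standard Gaussian tail function. Condition on $Z_0$, and put $d=|Z_0-x|/\sqrt t$. The event $\{\min_{[0,t]}Z\le x<Z_t\}$ has conditional probability $\Psi(d)$. This is immediate if $Z_0\le x$, and follows from the reflection principle otherwise. In both cases, the event $\{x-\sqrt t<Z_t\le x\}$ has conditional probability at least
$$\Psi(d)-\Psi(d+1)\ge(1-e^{-1/2})\,\Psi(d)\ge\Psi(d)/3.$$
This proves (17).

Put $p=\min_{[0,t]}f$ and $q=f'_t$. Since $A$ is continuous and bounded, there is a least $x_*$ with $A(x_*)\le x_*+q$. By minimality, $A(x_*)-A(x_*-\sqrt t)\le\sqrt t$. So (17) gives
$$R(x_*)-A(x_*)\le3\sqrt t,\qquad R(x_*)\le x_*+q+3\sqrt t<x_*+p.\tag{18}$$

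The supersolution property gives $\ell'_t\ge A(\ell'_t-q)$. Hence $\ell'_t-q\ge x_*$, and
$$\{\tau'>t\}\subset\{Z_t>x_*\}.$$

We claim that $\ell_t\le y$, where $y=x_*+p$. Otherwise, let $s=\inf\{r:\ell_r>y\}\le t$. Then $\ell\le y$ on $[0,s)$ and $\ell_s\ge y$. For every $x<y$, the subsolution property gives $x\le H_s(x)\le R(x_*)$. This contradicts (18), and the claim follows. Therefore
$$\{\tau<t\}\subset\{\min_{[0,t]}Z\le x_*\}.$$

The two inclusions give $\alpha\,Q(\tau<t<\tau')\le R(x_*)-A(x_*)\le3\sqrt t$. On $[t,\infty)$ we have $f-f'\ge p-q>3\sqrt t$. Apply Lemma 8 with $t_0=t$ and $m=3\sqrt t$. $\square$

### 4.3 Stability under shifts

Put $\beta=\rho W$ and $\omega_t(\varepsilon)=S_t(\beta-\varepsilon)-S_t(\beta+\varepsilon)\ge0$.

**Proposition 10.** *There is $\gamma=\gamma(\rho)\in(0,1/2]$, with $\gamma(0)=1/2$, such that for all $\mu$ and $\varepsilon>0$,*
$$\mathbb E\int_0^T\omega_t(\varepsilon)\,dt\le C(\alpha,\rho,T)\,\varepsilon^{2\gamma}.$$

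*Proof.* Suppose first that $\rho=0$. For a constant $c$, the barrier $\ell[c]$ is an admissible solution of (A) with $b=0$ and initial value $(\xi+c)^+$. By (16), $\omega(\varepsilon)\le\ell[-2\varepsilon]-\ell[\varepsilon]$. The claim follows from Theorem 1.

Now let $\rho>0$.

*Step 1: coupling.* Define the strictly positive stopping time
$$\sigma=\inf\Big\{t\ge0:\ \beta_t+\min_{[0,t]}\beta\ge3\sqrt t+4\varepsilon\Big\},$$
and put $\tilde\beta_t=\beta_t-2\beta_{t\wedge\sigma}$. By the reflection principle, $\tilde\beta$ has the same law as $\beta$.

On $\{\sigma<\infty\}$, take $f=\beta-2\varepsilon$ and $f'=\tilde\beta+\varepsilon$. The difference $f-f'$ is constant after $\sigma$, and
$$\min_{[0,\sigma]}f-f'_\sigma=3\sqrt\sigma+\varepsilon.$$
Lemma 9 applies path by path. With (16), it gives for $t\ge\sigma$
$$S_t(\beta-\varepsilon)\le\ell_t[f]\le\ell_t[f']+3\sqrt\sigma\le S_t(\tilde\beta+\varepsilon)+3\sqrt\sigma.$$
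Since $0\le S\le\alpha$, and $\tilde\beta$ has the law of $\beta$,
$$\mathbb E\,\omega_t(\varepsilon)\le\alpha\,\mathbb P(\sigma>t)+3\,\mathbb E\sqrt{\sigma\wedge t}.\tag{19}$$

*Step 2: the tail of $\sigma$.* Let $t_k=4^k\varepsilon^2$, let $\mathcal F_k$ be generated by $W$ up to time $t_k$, and put
$$U_k=t_k^{-1/2}\max_{[0,t_k]}|W|.$$
Doob's inequality gives $\mathbb EU_0\le2$ and $\mathbb E[U_{k+1}\mid\mathcal F_k]\le U_k/2+2$.

Write $\hat W_s=W_{t_k+s}-W_{t_k}$. On $\{U_k\le8\}$,
$$W_{t_{k+1}}+\min_{[0,t_{k+1}]}W\ge-16\sqrt{t_k}+\hat W_{3t_k}+\min_{[0,3t_k]}\hat W.$$
Also $3\sqrt{t_{k+1}}+4\varepsilon\le10\sqrt{t_k}$. So on $\{U_k\le8\}$,
$$\mathbb P(\sigma\le t_{k+1}\mid\mathcal F_k)\ge p_0:=\mathbb P\Big(W_3+\min_{[0,3]}W\ge16+10/\rho\Big)>0.$$

Let $V_k=(1+p_0U_k/4)\,\mathbf 1_{\{\sigma>t_k\}}$. Then
$$\mathbb E[V_{k+1}\mid\mathcal F_k]\le\Big(1-p_0\mathbf 1_{\{U_k\le8\}}+\frac{p_0U_k}8+\frac{p_0}2\Big)\mathbf 1_{\{\sigma>t_k\}}.$$
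If $U_k\le8$, the right side is at most $(1-p_0/2)V_k$. If $U_k>8$, put $y=p_0U_k/4>2p_0$. The right side is then at most
$$\frac{1+3y/4}{1+y}\,V_k\le(1-p_0/6)\,V_k.$$
Hence $\mathbb P(\sigma>t_k)\le\mathbb EV_k\le2(1-p_0/6)^k$. Define $\gamma\in(0,1/4)$ by $4^{-\gamma}=1-p_0/6$. It follows that
$$\mathbb P(\sigma>t)\le3(\varepsilon^2/t)^\gamma\qquad\text{for all }t>0.$$

Inserting this in (19) gives $\mathbb E\,\omega_t(\varepsilon)\le C\varepsilon^{2\gamma}(t^{-\gamma}+t^{1/2-\gamma})$. Integrate over $[0,T]$. $\square$

**Proof of Theorem 3.** By Proposition 10 and monotonicity in $\varepsilon$, almost surely
$$\lim_{\varepsilon\downarrow0}\omega_t(\varepsilon)=0\qquad\text{for almost every }t.\tag{20}$$
Fix a path of $W$ with this property. By (16), $\ell[\beta]=S(\beta)$ almost everywhere, hence everywhere by right-continuity. So $\Lambda=\ell[\beta]=S(\beta)$ is the only admissible solution. It lies below every solution, by the definition of $\ell[\beta]$. Adaptedness follows from the properties of $S$ noted after (16).

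It remains to show that $\Lambda$ is physical. Fix $t$ and put $x_\varepsilon=\ell_t[\beta-\varepsilon]+\varepsilon$. Since $\Lambda\le\ell[\beta-\varepsilon]$, the event defining $H_t(x_\varepsilon)$ implies absorption by time $t$ in the problem with forcing $\beta-\varepsilon$. Hence
$$H_t(x_\varepsilon)\le\ell_t[\beta-\varepsilon]<x_\varepsilon.$$
As $\varepsilon\downarrow0$, we have $x_\varepsilon\downarrow S_t(\beta)=\Lambda_t$. Together with admissibility, this gives $\Lambda_t=\inf\{x:H_t(x)<x\}$. $\square$

## 5. Proof of Theorem 4

Let $Q^N$ be the empirical measure of the paths $\xi^i+B^i$, $i\le N$. Then $\Lambda^N$ is a solution for $\beta$ under $Q^N$.

It is also admissible. Suppose that $y<\Delta\Lambda^N_t$ and $\alpha k/N\le y<\alpha(k+1)/N$. By (4), at least $k+1$ particles satisfy $\tau^{i,N}\ge t$ and $X^{i,N}_{t-}\le y$, which gives (2).

*Concentration along the completed graph.* Fix $f$ and a barrier $\ell$. When $\tau<\infty$, the point $(\tau,Z_\tau+f_\tau)$ lies on the completed graph of $\ell$, where we include the half-line $\{0\}\times(-\infty,\ell_0]$. The function $(t,x)\mapsto t+x$ is strictly increasing along this graph.

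Put $\Theta=\tau+Z_\tau+f_\tau$, with $\Theta=\infty$ if $\tau=\infty$. Each event
$$\{\tau<t\ \text{ or }\ Z_t+f_t\le x\},\qquad t\ge0,\quad x\le\ell_t,\tag{21}$$
says that the exit point lies in an initial segment of the graph. So it has the form $\{\Theta\le\vartheta\}$ or $\{\Theta<\vartheta\}$. The choice $x=\ell_t$ gives the event $\{\tau\le t\}$.

The Dvoretzky–Kiefer–Wolfowitz–Massart inequality [17] states that the empirical distribution function of $N$ i.i.d. variables deviates uniformly from the true one by more than $\eta$ with probability at most $2e^{-2N\eta^2}$. Hence, with probability at least $1-2e^{-2N\delta^2/\alpha^2}$, we have $\alpha|Q^N-Q|\le\delta$ on all the events (21) simultaneously.

*The sandwich.* Fix $\delta>0$ and condition on $W$. Apply the preceding bound to the two barriers
$$\ell^+=\ell[\beta-2\delta],\qquad\ell^-=\ell[\beta+2\delta],$$
each with its own forcing. Both are defined using $Q$. With conditional probability at least $1-4e^{-2N\delta^2/\alpha^2}$, the following hold under $Q^N$:

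- $\ell^++\delta$ is a supersolution for $\beta-\delta$;
- $\ell^--\delta$ is a subsolution for $\beta+\delta$.

Here we used that adding the same constant to a barrier and its forcing does not change the hitting time. Lemma 8, applied under $Q^N$, gives
$$\ell^--\delta\le\Lambda^N\le\ell^++\delta.$$

We also have $\ell^-\le\Lambda\le\ell^+$. So for each $i$, both $\tau^{i,N}$ and $\bar\tau^i$ lie between the hitting times of the $i$th path in the two shifted problems. This gives $\alpha d^N_t\le\ell^+_t-\ell^-_t+2\delta$.

Let $\mathcal E_\delta$ be the event that, for all $t\ge0$,
$$|\Lambda^N_t-\Lambda_t|\le\omega_t(3\delta)+\delta\qquad\text{and}\qquad\alpha\,d^N_t\le\omega_t(3\delta)+2\delta.$$
By (16), $\ell^+-\ell^-\le\omega(3\delta)$. We have therefore shown that
$$\mathbb P(\mathcal E_\delta^c\mid W)\le4e^{-2N\delta^2/\alpha^2}.\tag{22}$$

*The rate.* Put $\delta_k=k/\sqrt N$, and let $k_*$ be the first $k\ge1$ for which $\mathcal E_{\delta_k}$ holds. By (22), $k_*$ is almost surely finite, and
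$$\mathbb P(k_*=k\mid W)\le4e^{-2(k-1)^2/\alpha^2}.$$
Since $\omega$ depends only on $W$, Proposition 10 gives
$$\mathbb E\int_0^T\big(|\Lambda^N_t-\Lambda_t|+d^N_t\big)\,dt\le C\sum_{k\ge1}e^{-2(k-1)^2/\alpha^2}\big(\delta_k^{2\gamma}+\delta_k\big)\le CN^{-\gamma}.$$

*Almost sure convergence.* By (22) and the Borel–Cantelli lemma, for every rational $\delta>0$ the event $\mathcal E_\delta$ almost surely holds for all large $N$. With (20), this shows that almost surely $\Lambda^N_t\to\Lambda_t$ for almost every $t$. For monotone paths, convergence on a dense set containing the initial point $-1$ implies M1 convergence [20, Cor. 12.5.1]. $\square$
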